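\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\Gm}{{\mathbb G}_{\mathrm m}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Bir}{\operatorname{Bir}}
\newcommand{\bir}{\operatorname{bir}}
\newcommand{\rk}{\operatorname{rk}}
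\newcommand{\ord}{\operatorname{ord}}
\newcommand{\eps}{\varepsilon}

\title{Birational cancellation for algebraic tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ and $Y$ be varieties over a field of characteristic zero such that $X\times\Gm^n$ and $Y\times\Gm^n$ are isomorphic. It is known that $X$ and $Y$ need not be isomorphic. We prove that, for every $n$, they are birational and have the same class in the Grothendieck ring of varieties. Thus a Laurent polynomial ring over an affine domain of characteristic zero determines the fraction field of that domain. More generally, we show that Zariski's cancellation problem for function fields has a positive answer whenever the two sets of variables have enough monomials in common.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a field. In a cancellation problem, one fixes a $k$-variety $Z$ and asks how much of a variety $X$ can be recovered from the product $X\times Z$. The best known case is $Z=\A^n$; see \cite{AEH,IF}. This paper is about the case where $Z=\Gm^n$ is a split torus. For affine varieties it is called the {\it Laurent cancellation problem}: one is given an isomorphism of $k$-algebras
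\[A[x_1^{\pm1},\dots,x_n^{\pm1}]\cong B[y_1^{\pm1},\dots,y_n^{\pm1}],\]
and one wants to compare $A$ with $B$. This problem was studied by Yoshida \cite{Yoshida}, among others.

Under additional hypotheses, an isomorphism $X\times\Gm^n\cong Y\times\Gm^n$ forces $X$ and $Y$ to be isomorphic. Over the complex numbers, this is the case for affine curves (see Freudenburg \cite{Freudenburg}) and for smooth varieties of log general type, by a theorem of Iitaka and Fujita \cite{IF}. It is false in general. Dubouloz \cite{Dubouloz} constructed counterexamples which are smooth, affine and factorial, in every dimension at least two.

The basic mechanism behind the failure is the following. Let $\mathcal L$ be a line bundle of order $5$ on a variety $W$, and let $X$ and $Y$ be the $\Gm$-torsors over $W$ attached to $\mathcal L$ and $\mathcal L^{\otimes2}$. Each torsor becomes trivial on the total space of the other, so that
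\[X\times\Gm\cong X\times_WY\cong Y\times\Gm.\]
Here $X$ and $Y$ may well be non-isomorphic, but both are Zariski-locally trivial over $W$. In particular, they are birational, and they have the same class in the Grothendieck ring of varieties $K_0(\Var_k)$. This leaves the following form of the cancellation problem.

\begin{question}\label{mainq}
Let $X$ and $Y$ be $k$-varieties such that $X\times\Gm^n\cong Y\times\Gm^n$ for some $n\geq1$.

(i) Are $X$ and $Y$ birational?

(ii) Is $[X]=[Y]$ in $K_0(\Var_k)$?
\end{question}

Part (i) is the Laurent counterpart of the problem of comparing the fraction fields of two coefficient rings of a polynomial ring, which goes back to Abhyankar, Eakin and Heinzer \cite{AEH}. To our knowledge, neither part of Question~\ref{mainq} has been answered before, even for $n=1$.

The hypothesis of Question~\ref{mainq} implies that $X$ and $Y$ are stably birational. This is not enough for (i), since Beauville, Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer \cite{BCSS} found stably rational complex varieties which are not rational. The hypothesis also implies that $(\LL-1)^n([X]-[Y])=0$, where $\LL=[\A^1]$. One cannot simply cancel the first factor, since $K_0(\Var_k)$ has zero divisors in characteristic zero \cite{Poonen}. In fact, both parts of the question have a negative answer if the torus is replaced by an elliptic curve \cite{Shioda}.

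Our first main result answers Question~\ref{mainq} in characteristic zero, with no assumption on $n$ or on the varieties. We say that a variety is {\it ruled} if it is birational to $W\times\PP^1$ for some variety $W$.

\begin{theorem}\label{thm-varieties}
Let $k$ be a field of characteristic zero, and let $X$ and $Y$ be $k$-varieties such that $X\times\Gm^n\cong Y\times\Gm^n$. Then $X$ and $Y$ are birational, and $[X]=[Y]$ in $K_0(\Var_k)$. If $X$ is not ruled, then $X$ and $Y$ are isomorphic.
\end{theorem}

For the birational statement, much less than an isomorphism is needed. Let $F=K(x_1,\dots,x_n)$ be a purely transcendental extension of a field $K$. By a {\it monomial in $x$ over $K$} we mean an element $gx_1^{m_1}\cdots x_n^{m_n}$, where $g\in K^\times$ and $m_1,\dots,m_n\in\Z$. A list of $s$ monomials has an {\it exponent matrix}, with $s$ rows and $n$ columns. Zariski's cancellation problem for fields asks whether an equality $K(x_1,\dots,x_n)=L(y_1,\dots,y_n)$ implies $K\cong L$. By \cite{BCSS} it does not. We show that it does as soon as the two presentations share enough monomials.

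\begin{theorem}\label{thm-fields}
Let $k$ be a field of characteristic zero and $F/k$ be a finitely generated field extension. Suppose that
\[F=K(x_1,\dots,x_n)=L(y_1,\dots,y_n),\]
where $K$ and $L$ are subfields containing $k$, the $x_l$ are algebraically independent over $K$, and the $y_l$ are algebraically independent over $L$. Let $f_1,\dots,f_s\in F^\times$ be monomials both in $x$ over $K$ and in $y$ over $L$, and assume that the two exponent matrices $\alpha$ and $\beta$ have rank $n$. Then $K$ and $L$ are isomorphic over $k$.

Moreover, if $r$ is the rank of the $s\times2n$ matrix $(\alpha\ \beta)$, then $K$ is purely transcendental of degree $r-n$ over a subfield containing $k$.
\end{theorem}

We give two consequences. In the first one, the rings are not required to be Noetherian.

\begin{corollary}\label{cor-rings}
Let $k$ be a field of characteristic zero, and let $A$ and $B$ be integral $k$-algebras whose fraction fields are finitely generated over $k$. If the $k$-algebras $A[x_1^{\pm1},\dots,x_n^{\pm1}]$ and $B[y_1^{\pm1},\dots,y_n^{\pm1}]$ are isomorphic, then so are the fraction fields of $A$ and $B$.
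\end{corollary}

When a split torus acts on a variety, every invertible regular function is a semi-invariant, and so has a weight.

\begin{corollary}\label{cor-actions}
Let $k$ be a field of characteristic zero, and let $U$ be a $k$-variety with two faithful actions of $\Gm^n$. Assume that, for each action, the weights of the invertible regular functions on $U$ form a subgroup of finite index in $\Z^n$. Then the two actions are conjugate under a birational automorphism of $U$.
\end{corollary}

In the example coming from $\mathcal L$, the two $\Gm$-actions on $X\times_WY$ commute, and one compares $X$ and $Y$ through the common quotient $W$. The difficulty in Theorem~\ref{thm-varieties} is that the two torus actions on $U=X\times\Gm^n\cong Y\times\Gm^n$ need not commute, or even lie in a common algebraic group. However, their actions on invertible functions always commute. To exploit this, we attach to a list of invertible functions $f$ on a smooth variety $U$ and to a real vector $w$ an alternating sum $\Theta^n_w(U,f)$ of boundary strata of a compactification of $U$. The sum is unchanged when $w$ is translated in the direction of either torus. It equals $[X]$ for one value of $w$ and $[Y]$ for another.

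The construction is modeled on the motivic nearby fiber of Denef and Loeser \cite{DL} and its version for several functions \cite{GLM}. We check that it is well defined by weak factorization, as Bittner \cite{Bittner} did for the nearby fiber. The signs are given by the bounded Euler characteristic used by Hrushovski and Kazhdan \cite{HK}, and motivic volumes of the fibers of a tropicalization map were studied by Nicaise and Payne \cite{NP}. The idea of extracting birational information from such sums is due to Nicaise and Shinder \cite{NS} and to Kontsevich and Tschinkel \cite{KT}; see also \cite{NO}. The additional point here is to take $w$ irrational. If the coordinates of $w$ span a $\Q$-vector space of dimension at least $n$, then only strata of codimension at least $n$ contribute. This allows us to remove a factor $\Gm^n$ from each term separately, and so to work in dimension $\dim X$ rather than $\dim U$.

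Our proofs rely on resolution of singularities and weak factorization, and Question~\ref{mainq} is not settled here in positive characteristic. We also make no claim about products with $\A^n$.

\subsection*{Notation}
From now on, $k$ is a field of characteristic zero, not necessarily algebraically closed. All schemes are separated and of finite type over $k$, and products are taken over $k$. A variety is an integral scheme. If $X$ is a variety, then $\mathcal O(X\times\Gm^n)=\mathcal O(X)[x_1^{\pm1},\dots,x_n^{\pm1}]$ and $\mathcal O(X)$ is a domain. Hence every invertible function on $X\times\Gm^n$ has the form $gx_1^{m_1}\cdots x_n^{m_n}$ with $g\in\mathcal O(X)^\times$. We regard an $s\times n$ integer matrix also as a linear map $\R^n\to\R^s$.

\section{Preliminaries}

\subsection{Grothendieck Groups in Bounded Dimension}

Varieties with the same class in $K_0(\Var_k)$ need not be birational \cite{Borisov}, so we must keep track of dimensions. For an integer $m$, let $K_0(\Var_k^{\leq m})$ be the abelian group with one generator $[V]$ for each isomorphism class of schemes of dimension at most $m$, and with one relation $[V]=[Z]+[V\setminus Z]$ for each closed subscheme $Z$ of such a scheme $V$. It has a natural homomorphism to $K_0(\Var_k)$.

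Let $\Bir_m$ be the set of birational equivalence classes of $m$-dimensional varieties. Sending a scheme to the sum of its reduced irreducible components of dimension $m$ is compatible with the relations, and defines a homomorphism
\[\bir\colon K_0(\Var_k^{\leq m})\to\Z[\Bir_m]\]
to the free abelian group on $\Bir_m$.

If $V\to W$ is a Zariski-locally trivial fibration with fiber $\Phi$ and $\dim V\leq m$, then $[V]=[W\times\Phi]$ in $K_0(\Var_k^{\leq m})$, as one sees by stratifying $W$.

\subsection{Polyhedra}

By an {\it open polyhedron} we mean a subset of a finite-dimensional real vector space defined by finitely many affine equations and finitely many strict affine inequalities. A non-empty open polyhedron $P$ is convex and open in its affine span, hence homeomorphic to $\R^{\dim P}$. We set
\[\eps(P)\coloneqq\begin{cases}(-1)^{\dim P}&\text{if $P$ is non-empty and bounded,}\\ 0&\text{otherwise.}\end{cases}\]
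This number is preserved by injective affine maps. It is the bounded Euler characteristic of $P$ (cf.\ \cite{HK,NP}). We include a proof of the additivity property that we need.

\begin{lemma}\label{additivity}
Let $J$ be a finite set and $P\subset\R_{>0}^J$ be an open polyhedron. If $P$ is the disjoint union of open polyhedra $P_1,\dots,P_q$, then $\eps(P)=\eps(P_1)+\dots+\eps(P_q)$.
\end{lemma}

\begin{proof}
Let $\phi\colon\R^J\to\R$ be the sum of the coordinates, and let $\chi_c$ be the Euler characteristic with compact supports, which is additive on semi-algebraic sets. It is enough to show that
\[\eps(Q)=\chi_c(Q\cap\{\phi\leq R\})\]
for every open polyhedron $Q\subset\R_{>0}^J$ and all sufficiently large $R$. This is clear if $Q$ is bounded. If $Q$ is unbounded, then $\phi$ takes all sufficiently large values on $Q$. In this case $Q\cap\{\phi<R\}$ and $Q\cap\{\phi=R\}$ are non-empty open polyhedra of dimensions $\dim Q$ and $\dim Q-1$, and their Euler characteristics cancel.
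\end{proof}

For $w=(w_1,\dots,w_s)\in\R^s$, we write $\rk(w)$ for the dimension of the $\Q$-vector space spanned by $w_1,\dots,w_s$.

\begin{lemma}\label{rank}
Let $\gamma$ be an $s\times q$ integer matrix and $c\in\R^q$. Then $\rk(\gamma c)\leq q$. If the coordinates of $c$ are linearly independent over $\Q$, then $\rk(\gamma c)$ is equal to the rank of $\gamma$.
\end{lemma}

\begin{proof}
The $\Q$-span of the coordinates of $\gamma c$ is the image of the row space of $\gamma$ under the map $\Q^q\to\R$ given by $v\mapsto v\cdot c$. This map is injective when the coordinates of $c$ are linearly independent.
\end{proof}

\subsection{Compactifications}

Let $U$ be a smooth variety of dimension $d$. An {\it snc compactification} of $U$ is a smooth proper variety $\overline U$ containing $U$ as an open subvariety, such that $D=\overline U\setminus U$ is a simple normal crossings divisor. It exists by the theorems of Nagata and Hironaka. We denote the irreducible components of $D$ by $D_i$, $i\in I$, and for $J\subset I$ we set
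\[D_J^\circ\coloneqq\bigcap_{i\in J}D_i\setminus\bigcup_{i\notin J}D_i.\]
Thus $D_\emptyset^\circ=U$, and each $D_J^\circ$ is either empty or smooth of pure dimension $d-|J|$.

A smooth closed subvariety $Z\subset\overline U$ has {\it normal crossings} with $D$ if, at each point of $Z$, there is a regular system of parameters in which $Z$ is defined by some of the parameters and each $D_i$ through the point is defined by one of them. We use the weak factorization theorem in the following form.

\begin{theorem}[{\cite[Theorem 0.3.1 and the remarks following it]{AKMW}}]\label{factorization}
Any two snc compactifications of a smooth variety $U$ are joined by a finite chain of snc compactifications of $U$ with the following property. Of any two consecutive terms, one is the blowup of the other along a smooth closed subvariety which is contained in the boundary and has normal crossings with it.
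\end{theorem}

\section{Boundary Classes}

In this section, $U$ is a smooth variety of dimension $d$ and $f=(f_1,\dots,f_s)$ is a list of invertible regular functions on $U$. We also fix a vector $w\in\R^s$ and an integer $n$ with $0\leq n\leq\rk(w)$.

Choose an snc compactification $\overline U$ of $U$. Each boundary component $D_i$ has an {\it order vector}
\[a_i\coloneqq(\ord_{D_i}f_1,\dots,\ord_{D_i}f_s)\in\Z^s.\]
For $J\subset I$, consider the open polyhedron
\[P_J\coloneqq\Big\{c\in\R_{>0}^J:\ \sum_{i\in J}c_ia_i=w\Big\}.\]
Here $\R_{>0}^\emptyset$ is a point. By Lemma~\ref{rank},
\begin{equation}\label{codim}
P_J\neq\emptyset\quad\Longrightarrow\quad|J|\geq\rk(w)\geq n.
\end{equation}
Therefore the next definition makes sense.

\begin{definition}\label{def-theta}
The {\it boundary class} of $(U,f)$ at $w$ is
\[\Theta^n_w(U,f)\coloneqq\sum_{J\subset I,\ P_J\neq\emptyset}\eps(P_J)\,[D_J^\circ\times\Gm^{|J|-n}]\ \in\ K_0(\Var_k^{\leq d-n}).\]
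\end{definition}

\begin{proposition}\label{independence}
The class $\Theta^n_w(U,f)$ does not depend on the snc compactification $\overline U$.
\end{proposition}

\begin{proof}
By Theorem~\ref{factorization}, we only have to compare $\overline U$ with its blowup $\overline U'$ along a smooth closed subvariety $Z\subset D$ which has normal crossings with $D$. We may assume that $Z$ has codimension at least two in $\overline U$. Let
\[A\coloneqq\{i\in I:\ Z\subset D_i\},\]
which is non-empty, and write the codimension of $Z$ as $|A|+e$, where $e\geq0$.

The boundary components of $\overline U'$ are the strict transforms $D_i'$ of the $D_i$ and the exceptional divisor, which we call $D_0'$ (we assume that $0\notin I$). The order vector of $D_i'$ is $a_i$ for $i\in I$. At the generic point of $Z$, each of the functions $f_1,\dots,f_s$ is a unit times a monomial in local equations of the $D_i$ with $i\in A$. Hence the order vector of $D_0'$ is
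\[a_0=\sum_{i\in A}a_i.\]
For $J'\subset I\cup\{0\}$, we write $S_{J'}$ for the corresponding stratum of $\overline U'$ and $P'_{J'}$ for the corresponding polyhedron.

If $J\subset I$, then $S_J\cong D_J^\circ\setminus Z$ and $P'_J=P_J$. Set $Z_J\coloneqq Z\cap D_J^\circ$. This is empty unless $A\subset J$, and if it is non-empty it has pure dimension $d-|J|-e$. Every subset of $I\cup\{0\}$ containing $0$ can be written in exactly one way as
\[J(A')\coloneqq\{0\}\cup A'\cup(J\setminus A),\qquad A'\subset A\subset J\subset I,\]
and the stratum $S_{J(A')}$ lies over $Z_J$. It is therefore enough to fix $J\supset A$ and to prove that
\begin{equation}\label{goal}
\sum_{A'\subset A}\eps(P'_{J(A')})\,[S_{J(A')}\times\Gm^{|J(A')|-n}]=\eps(P_J)\,[Z_J\times\Gm^{|J|-n}]
\end{equation}
in $K_0(\Var_k^{\leq d-n})$, where the terms with an empty polyhedron are omitted.

\begin{claim}\label{claim-polyhedra}
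If $P_J$ is empty, then so are all the $P'_{J(A')}$. Moreover,
\[\sum_{A'\subsetneq A}\eps(P'_{J(A')})=\eps(P_J)\qquad\text{and}\qquad\eps(P'_{J(A)})=-\eps(P_J).\]
\end{claim}

Let $\pi\colon\R^{J(A')}\to\R^J$ be the linear map sending $c'$ to the vector $c$ given by
\[c_i=\begin{cases}c_0'+c_i'&\text{if }i\in A',\\ c_0'&\text{if }i\in A\setminus A',\\ c_i'&\text{if }i\in J\setminus A.\end{cases}\]
By the formula for $a_0$, we have $\sum c'_ia_i=\sum c_ia_i$. Thus $\pi$ maps $P'_{J(A')}$ into $P_J$, which gives the first assertion.

If $A'\neq A$, then $\pi$ is injective. The image of $P'_{J(A')}$ consists of those $c\in P_J$ for which the set of indices in $A$ where $\min_{i\in A}c_i$ is attained is exactly $A\setminus A'$. As $A'$ runs over the proper subsets of $A$, these images form a partition of $P_J$ into open polyhedra. The first equality now follows from Lemma~\ref{additivity}.

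If $A'=A$, then the linear isomorphism $c'\mapsto(\pi(c'),c_0')$ identifies $P'_{J(A)}$ with
\[\{(c,t):\ c\in P_J,\ 0<t<c_i\text{ for all }i\in A\}.\]
Suppose that $P_J$ is non-empty. Then this polyhedron has dimension $\dim P_J+1$, and, since $A\neq\emptyset$, it is bounded if and only if $P_J$ is. This gives the second equality and proves Claim~\ref{claim-polyhedra}.

In view of the claim, we may assume that $P_J$ is non-empty. Then $|J|\geq n$ by \eqref{codim}, and we can set $V\coloneqq Z_J\times\Gm^{|J|-n}$. Note that $\dim V\leq d-n-e$.

\begin{claim}\label{claim-strata}
Suppose that $P'_{J(A')}$ is non-empty. In $K_0(\Var_k^{\leq d-n})$ we have
\[[S_{J(A')}\times\Gm^{|J(A')|-n}]=\begin{cases}[V\times\A^e]&\text{if }A'\neq A,\\ [V\times(\A^e\setminus\{0\})]&\text{if }A'=A.\end{cases}\]
\end{claim}

The divisor $D_0'$ is the bundle of lines in the normal bundle $N$ of $Z$. There is a natural surjection $N\to\bigoplus_{i\in A}\mathcal O(D_i)|_Z$, whose kernel has rank $e$. For $i\in A$, the divisor $D_i'$ meets $D_0'$ in the hyperplane where the $i$-th component of this map vanishes. For $i\in I\setminus A$, the divisor $D_i'$ is the full preimage of $D_i$. Zariski-locally on $Z$, the surjection splits and all of these bundles are trivial. It follows that $S_{J(A')}\to Z_J$ is a Zariski-locally trivial fibration, with fiber
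\[\Gm^{|A|-|A'|-1}\times\A^e\quad\text{if }A'\neq A,\qquad\qquad\PP^{e-1}\quad\text{if }A'=A.\]
(When $e=0$, the second fiber is empty.) We have $|J(A')|=|J|-|A|+|A'|+1$. If $A'\neq A$, the total number of factors $\Gm$ is therefore $|J|-n$, and we obtain $[V\times\A^e]$. If $A'=A$, we obtain $[V\times\PP^{e-1}\times\Gm]$. This is equal to $[V\times(\A^e\setminus\{0\})]$, because $\A^e\setminus\{0\}$ is a $\Gm$-torsor over $\PP^{e-1}$. All the schemes involved have dimension at most $d-n$, so Claim~\ref{claim-strata} is proved.

By the two claims, the left side of \eqref{goal} is
\[\eps(P_J)\,[V\times\A^e]-\eps(P_J)\,[V\times(\A^e\setminus\{0\})]=\eps(P_J)\,[V],\]
which is the right side.
\end{proof}

The boundary class changes when $U$ is replaced by an open subvariety, but its top-dimensional part does not.

\begin{proposition}\label{shrinking}
Let $U'\subset U$ be a non-empty open subvariety. Then
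\[\bir\Theta^n_w(U',f|_{U'})=\bir\Theta^n_w(U,f)\]
in $\Z[\Bir_{d-n}]$.
\end{proposition}

\begin{proof}
Stratify the reduced complement $U\setminus U'$ by its iterated singular loci, and remove the connected components of the strata one at a time, starting from the deepest stratum. This reduces us to the case where $U'=U\setminus Z$ for a smooth closed subvariety $Z\subsetneq U$.

By embedded resolution, we may choose $\overline U$ so that the closure $\overline Z$ is smooth and has normal crossings with $D$. The blowup of $\overline U$ along $\overline Z$ is then an snc compactification of $U'$. Its boundary consists of the strict transforms of the $D_i$ and of the preimage $D_0'$ of $\overline Z$. The functions $f_1,\dots,f_s$ are invertible along $Z$, so the order vector of $D_0'$ is zero. Hence the polyhedron attached to $J\cup\{0\}$ is $P_J\times\R_{>0}$. It is empty or unbounded, and so the strata inside $D_0'$ do not contribute.

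For $J\subset I$, the polyhedron is still $P_J$, and the stratum is $D_J^\circ\setminus\overline Z$. Since $\overline Z$ has normal crossings with $D$ and is not contained in $D$, it meets $D_J^\circ$ transversally. Thus $D_J^\circ\setminus\overline Z$ is dense in $D_J^\circ$, and the two sums have the same image under $\bir$.
\end{proof}

\section{Products with Tori}

\subsection{The Boundary Class of a Product}

Let $X$ be a smooth variety and $f=(f_1,\dots,f_s)$ be a list of invertible functions on $X\times\Gm^n$. We may write
\[f_h=g_h\,x_1^{\alpha_{h1}}\cdots x_n^{\alpha_{hn}},\qquad g_h\in\mathcal O(X)^\times,\]
where $\alpha=(\alpha_{hl})$ is the exponent matrix of $f$.

\begin{proposition}\label{product}
Assume that $\alpha$ has rank $n$, and let $w,w'\in\R^s$ satisfy $\rk(w)\geq n$ and $\rk(w')\geq n$. The following hold in $K_0(\Var_k^{\leq\dim X})$.
\begin{enumerate}
\item If $w-w'\in\alpha(\R^n)$, then $\Theta^n_w(X\times\Gm^n,f)=\Theta^n_{w'}(X\times\Gm^n,f)$.
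\item If $w\in\alpha(\R^n)$, then $\Theta^n_w(X\times\Gm^n,f)=[X]$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\overline X$ be an snc compactification of $X$, with boundary components $D_i$, $i\in I$, and let $a_i$ be the order vector of $(g_1,\dots,g_s)$ along $D_i$. By Proposition~\ref{independence}, we may compute on the compactification $\overline X\times(\PP^1)^n$. The order vector of $f$ along $D_i\times(\PP^1)^n$ is $a_i$. Along $\{x_l=0\}$ it is the $l$-th column of $\alpha$, and along $\{x_l=\infty\}$ it is the negative of that column.

Since $\{x_l=0\}$ and $\{x_l=\infty\}$ are disjoint, we may index the strata by pairs $(J,\eta)$, where $J\subset I$ and $\eta\in\{+,0,-\}^n$. The value of $\eta_l$ is $+$, $0$ or $-$ according to whether $x_l$ is zero, invertible or infinite on the stratum. If $\eta$ has $z$ zero entries, the stratum is $D_J^\circ\times\Gm^z$, and it lies on $|J|+n-z$ boundary components. The scheme attached to $(J,\eta)$ in Definition~\ref{def-theta} is therefore
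\[D_J^\circ\times\Gm^z\times\Gm^{|J|-z}=D_J^\circ\times\Gm^{|J|},\]
whenever the polyhedron of $(J,\eta)$ is non-empty. Observe that this scheme does not depend on $\eta$.

After changing the signs of some coordinates, the polyhedron of $(J,\eta)$ becomes
\[P_{J,\eta}=\Big\{(c,b)\in\R_{>0}^J\times\R^n:\ \sum_{i\in J}c_ia_i+\alpha b=w,\ \operatorname{sign}(b)=\eta\Big\}.\]
Consider also the open polyhedron
\[Q_J\coloneqq\Big\{c\in\R_{>0}^J:\ \sum_{i\in J}c_ia_i\in w+\alpha(\R^n)\Big\}.\]
Because $\alpha$ is injective, for each $c\in Q_J$ there is a unique $b$ with $\sum c_ia_i+\alpha b=w$, and $b$ is an affine function of $c$. Hence the projection $(c,b)\mapsto c$ identifies the $P_{J,\eta}$ affinely with the members of a partition of $Q_J$ into open polyhedra. By Lemma~\ref{additivity}, we have $\sum_\eta\eps(P_{J,\eta})=\eps(Q_J)$, and so
\begin{equation}\label{formula}
\Theta^n_w(X\times\Gm^n,f)=\sum_{J\subset I}\eps(Q_J)\,[D_J^\circ\times\Gm^{|J|}].
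\end{equation}

The right side of \eqref{formula} only depends on the coset $w+\alpha(\R^n)$, which proves (1). Suppose now that $w\in\alpha(\R^n)$. Then each $Q_J$ is stable under multiplication by positive scalars, so it is empty or unbounded when $J\neq\emptyset$. On the other hand, $Q_\emptyset$ is a point. The sum \eqref{formula} reduces to $[D_\emptyset^\circ]=[X]$, which proves (2).
\end{proof}

\subsection{Cancellation}

It remains to apply Proposition~\ref{product} to two product structures at once. Let $\alpha$ and $\beta$ be $s\times n$ integer matrices of rank $n$, and let $r\geq n$ be the rank of $(\alpha\ \beta)$. Choose $b,b'\in\R^n$ whose $2n$ coordinates are linearly independent over $\Q$, and set $u\coloneqq\alpha b$ and $v\coloneqq\beta b'$. By Lemma~\ref{rank},
\begin{equation}\label{vectors}
u\in\alpha(\R^n),\qquad v\in\beta(\R^n),\qquad\rk(u)=\rk(v)=n,\qquad\rk(u+v)=r.
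\end{equation}
In particular, $\Theta^n_w$ is defined for $w=u$, $w=v$ and $w=u+v$.

\begin{proof}[Proof of Theorem~\ref{thm-fields}]
Let $X$ and $Y$ be smooth varieties with function fields $K$ and $L$. They have the same dimension $m$. After shrinking them, we may assume that $f=(f_1,\dots,f_s)$ is a list of invertible functions on both $X\times\Gm^n$ and $Y\times\Gm^n$. These two varieties are models of $F$, so they have a common non-empty open subvariety, on which the two lists agree. By Proposition~\ref{shrinking}, for every $w\in\R^s$ with $\rk(w)\geq n$ we may define
\[\theta(w)\coloneqq\bir\Theta^n_w(X\times\Gm^n,f)=\bir\Theta^n_w(Y\times\Gm^n,f)\ \in\ \Z[\Bir_m].\]

Let $u$ and $v$ be as in \eqref{vectors}. Proposition~\ref{product}, applied to $X\times\Gm^n$, gives $\theta(u)=\bir[X]$ and $\theta(u+v)=\theta(v)$. Applied to $Y\times\Gm^n$, it gives $\theta(v)=\bir[Y]$ and $\theta(u+v)=\theta(u)$. Therefore
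\[\bir[X]=\theta(u)=\theta(u+v)=\theta(v)=\bir[Y].\]
This means that $X$ and $Y$ are birational, that is, $K\cong L$ over $k$.

For the last assertion, compute $\theta(u+v)$ from Definition~\ref{def-theta}. Since $\Z[\Bir_m]$ is free on $\Bir_m$ and $\theta(u+v)=\bir[X]$, the variety $X$ is birational to $W\times\Gm^{|J|-n}$, where $W$ is a component of some stratum $D_J^\circ$ with $P_J\neq\emptyset$. By \eqref{codim}, we have $|J|\geq\rk(u+v)=r$. Hence $K$ is purely transcendental of degree $r-n$ over the function field of $W\times\Gm^{|J|-r}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-varieties}]
Identify $X\times\Gm^n$ and $Y\times\Gm^n$ with a single variety $U$, and let $x_1,\dots,x_n$ and $y_1,\dots,y_n$ be the coordinates on the two torus factors. The functions
\[f\coloneqq(x_1,\dots,x_n,y_1,\dots,y_n)\]
are invertible on $U$, so they are monomials for both product structures. The exponent matrices have the block form
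\[\alpha=\begin{pmatrix}I_n\\ M\end{pmatrix},\qquad\beta=\begin{pmatrix}M'\\ I_n\end{pmatrix},\]
where $M$ and $M'$ are $n\times n$ integer matrices. Both $\alpha$ and $\beta$ have rank $n$, so $X$ and $Y$ are birational by Theorem~\ref{thm-fields}.

Next, we compare the classes of $X$ and $Y$. If $X$ is smooth, then so are $U$ and $Y$. Taking $u$ and $v$ as in \eqref{vectors} and using Proposition~\ref{product} for both product structures on $U$, we get
\[[X]=\Theta^n_u(U,f)=\Theta^n_{u+v}(U,f)=\Theta^n_v(U,f)=[Y]\]
in $K_0(\Var_k^{\leq\dim X})$, hence in $K_0(\Var_k)$.

We deduce that $[X]=[Y]$ for all reduced schemes with $X\times\Gm^n\cong Y\times\Gm^n$, by induction on the dimension. The smooth locus of $X\times\Gm^n$ is $X_{\mathrm{sm}}\times\Gm^n$, and its connected components are the products of $\Gm^n$ with the connected components of $X_{\mathrm{sm}}$. The same holds for $Y$. The given isomorphism matches these components, so $[X_{\mathrm{sm}}]=[Y_{\mathrm{sm}}]$ by the smooth case. It also restricts to an isomorphism $X_{\mathrm{sing}}\times\Gm^n\cong Y_{\mathrm{sing}}\times\Gm^n$ of the reduced singular loci. These have smaller dimension, so $[X_{\mathrm{sing}}]=[Y_{\mathrm{sing}}]$ by induction. Adding the two equalities gives $[X]=[Y]$.

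Finally, suppose that the variety $X$ is not ruled. By the last assertion of Theorem~\ref{thm-fields}, the matrix $(\alpha\ \beta)$ has rank $n$. Thus $\beta=\alpha C$ for some $n\times n$ matrix $C$. Comparing blocks, we find that $C=M'$ and $MM'=I_n$. Hence $M$ defines an automorphism $\mu$ of $\Gm^n$. On $X\times\Gm^n$ we have $(y_1,\dots,y_n)=g\cdot\mu(x_1,\dots,x_n)$ for some morphism $g\colon X\to\Gm^n$. The closed subscheme $\{y_1=\dots=y_n=1\}$ of $U$ is isomorphic to $Y$, and it is also the graph of the morphism $X\to\Gm^n$ given by $p\mapsto\mu^{-1}(g(p)^{-1})$. We conclude that $X\cong Y$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-rings}]
Identify the two Laurent polynomial rings. Let $F$ be their fraction field, and let $K$ and $L$ be the fraction fields of $A$ and $B$. The units of a Laurent polynomial ring over a domain are monomials. Hence $x_1,\dots,x_n,y_1,\dots,y_n$ are monomials for both presentations of $F$, and each exponent matrix contains $I_n$ as a block. Theorem~\ref{thm-fields} applies.
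\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-actions}]
Consider the first action. If $h\in\mathcal O(U)^\times$, then $(t,p)\mapsto h(t\cdot p)$ is an invertible function on $\Gm^n\times U$, so it is the product of a character of $\Gm^n$ and a function on $U$. Setting $t=1$ shows that this function is $h$. Thus $h$ is a semi-invariant, as stated in the introduction.

A faithful action of a torus on a variety is generically free. By Rosenlicht's theorem on generic quotients \cite{Rosenlicht} and Hilbert's Theorem 90, we have $k(U)=K(x_1,\dots,x_n)$, where $K$ is the field of invariants and the $x_l$ are algebraically independent semi-invariants whose weights are the standard basis of $\Z^n$. Every semi-invariant is then a monomial in $x$ over $K$, with exponent vector equal to its weight. In the same way, the second action gives a presentation $k(U)=L(y_1,\dots,y_n)$.

By assumption, there is a finite list of invertible functions on $U$ whose weights span $\Q^n$ for each of the two actions. Theorem~\ref{thm-fields} yields a $k$-isomorphism $K\to L$. Its extension by $x_l\mapsto y_l$ is a $k$-automorphism of $k(U)$ which carries one action to the other.
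\end{proof}

\begin{remark}
Theorem~\ref{thm-fields} also gives a criterion for a torus in a Cremona group to be linearizable. Suppose that $\Gm^n$ acts faithfully and birationally on $\A^d$, and that $n$ of the coordinates, say $z_1,\dots,z_n$, are semi-invariants with linearly independent weights. Take $L=k(z_{n+1},\dots,z_d)$ and $f=(z_1,\dots,z_n)$. The argument above shows that the field of invariants is purely transcendental over $k$, and that the action is birationally conjugate to a linear one.
\end{remark}

\end{document}
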